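\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{introTheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\rank}{rank}

\title[Convexity for spherical singularities]{A convexity theorem for integrable systems with spherical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
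We prove that if all the fibers of a real-analytic integrable system on a compact simply connected symplectic manifold are smooth isotropic submanifolds, then the system has global continuous action variables, and these identify its base with a convex rational polytope. No group action and no nondegeneracy condition is assumed. We determine the possible faces of codimension two and compute the fundamental group of every fiber from the polytope. We also show that a projective manifold carrying such a system is uniruled. In a last part we compare these results with the bending flows and with toric degenerations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Near a compact regular fiber, an integrable Hamiltonian system is described by its action--angle variables. Whether these local descriptions fit together is decided at the singular fibers. When the singularities are nondegenerate and elliptic, the base is an integral affine manifold with convex corners, the model being the polytopes of Atiyah, Guillemin--Sternberg and Delzant \cite{Ati,GS,Del}. The other nondegenerate singularities \cite{Zung96} destroy this picture. Hyperbolic ones make the base branch, and focus--focus ones create monodromy, in the presence of which convexity can fail \cite{RWZ}.

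Some very degenerate systems behave much better. Bouloc \cite{Bou} proved that the singular fibers of the bending flows of Kapovich and Millson \cite{KM} are smooth isotropic submanifolds, and proposed the name \emph{spherical singularities} for this phenomenon. The same property holds for Gel'fand--Cetlin systems \cite{BMZ,CKO} and for compactified Ruijsenaars--Schneider systems \cite{FD}, and the class is the subject of Kerr's thesis \cite{Kerr}. These examples share a second feature: they have continuous action variables whose image is a convex polytope (see the survey \cite{Zung26}). The polytope is each time known beforehand from a group action, and the smoothness of the fibers is then checked by a computation. Both features are expected to be related to toric degenerations \cite{HK}, and the study of the corresponding singular fibers is among the open problems of \cite{BMMT}.

In this paper we show that the first feature implies the second. Let $(M,\omega)$ be a real-analytic symplectic manifold of dimension $2n$, and let $F:M\to\R^m$ be an analytic map whose components Poisson-commute. A \emph{fiber} is a connected component of a level set of $F$. The \emph{base} $B$ is the space of fibers, and $\pi:M\to B$ is the projection. We call $F$ a \emph{spherical system} if every fiber is a compact smooth isotropic submanifold. This forces $F$ to have rank $n$ almost everywhere. We do not ask the fibers to be homogeneous, and we assume nothing on the derivatives of $F$ along them.

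\begin{introTheorem}\label{thm:A}
Let $F$ be a spherical system on a compact simply connected manifold $M$. There is a homeomorphism $a:B\to\Delta$ onto a convex polytope $\Delta\subset\R^n$ with rational normals, such that on a dense open subset of $M$ the map $a\circ\pi$ is the momentum map of a free analytic action of $\T^n=\R^n/\Z^n$ whose orbits are fibers.
\end{introTheorem}

If $\pi_1(M)$ is only finite, the theorem applies to the universal cover, and $B$ is the quotient of a polytope by a finite group of integral affine maps. The polytope $\Delta$ need not be simple. It is nevertheless far from arbitrary, and it controls the topology of the fibers. By the \emph{normal} of a facet we mean its primitive inward normal in $\Z^n$.

\begin{introTheorem}\label{thm:B}
Under the same hypotheses:
\begin{enumerate}
\item Let $v,v'$ be the normals at a face of codimension two, and let $k$ be the index of $\Z v+\Z v'$ in $(\R v+\R v')\cap\Z^n$. Then $k$ is $1$, $2$ or $4$, and $v+v'\in k\Z^n$. The generic fiber over this face is a bundle over $\T^{n-2}$ whose fiber is respectively a point, $S^2$ or $\RP^2$.
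\item Every fiber over the interior of $\Delta$ is Lagrangian and homotopy equivalent to $\T^n$.
\item Every fiber over the relative interior of a face $\Phi$ has fundamental group $\Z^n/\Lambda_\Phi$. Here $\Lambda_\Phi$ is generated by the normals of the facets containing $\Phi$ and by the vectors $(v+v')/2$ of the faces of codimension two containing $\Phi$ for which $k>1$. In particular this group is abelian of rank $\dim\Phi$.
\end{enumerate}
\end{introTheorem}

We also obtain an obstruction to the existence of spherical systems. Measure each facet of $\Delta$ so that the lattice of integer vectors tangent to it has covolume one.

\begin{introTheorem}\label{thm:C}
Under the same hypotheses,
\[ \int_M\frac{\omega^n}{n!}=\vol\Delta,\qquad \int_M c_1(M)\,\frac{\omega^{n-1}}{(n-1)!}=\vol\partial\Delta>0. \]
If $M$ is projective and $\omega$ is a K\"ahler form, then $M$ is uniruled.
\end{introTheorem}

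The classical convexity proofs start from a local normal form, and none is available here. We get local convexity from symplectic rigidity instead: a reflex angle in the base would produce an overtwisted contact manifold with a symplectic filling. The link between reflex angles and overtwistedness comes from contact toric geometry, see Lerman \cite{Ler} and \cite[Theorem~3.11]{MNRSTW}. Holomorphic curves were also used by Shelukhin, Tonkonog and Vianna \cite{STV} to constrain bases of Lagrangian fibrations. The models with fiber $S^2$ or $\RP^2$ are the round geodesic flows and are not new (compare \cite{Kerr}).

In \S\ref{s:base} we stratify the base and construct symplectic slices. In \S\ref{s:actions} we show that there is no monodromy and define the action map. Its local convexity outside a set of codimension three is proved in \S\ref{s:local}, and Theorem~\ref{thm:A} follows in \S\ref{s:global}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in \S\ref{s:fibers}. Finally \S\ref{s:relation} discusses examples and shows that smoothness and isotropy are both needed.

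\section{Geometry of the base}\label{s:base}

\subsection{Notations}

We write $L_b=\pi^{-1}(b)$, and we define Hamiltonian vector fields by $\iota_{X_f}\omega=-df$. Unless otherwise stated, \emph{definable} means globally subanalytic. We use freely cell decomposition, Whitney stratifications, Sard's theorem and Hardt's triviality theorem for definable maps \cite{vdD,vdDM}. We also use general position in the following form. Removing from a manifold a closed definable set of codimension at least two preserves connectedness. The inclusion of the complement is onto on $\pi_1$, with kernel normally generated by the meridians of the pieces of codimension two.

Until the end of \S\ref{s:local}, $M$ is either compact or a small definable saturated neighborhood of a fiber. The base $B$ is then a definable set and $\pi$ is a proper definable map \cite[Chapter~10]{vdD}. The map $F$ factors through a finite-to-one map on $B$, so $\dim B\le n$.

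We need four results of symplectic topology, in which $L$ is a closed manifold, and the local-to-global principle for convexity.
\begin{itemize}
\item[(R1)] Every closed exact Lagrangian submanifold of $T^*L$ meets the zero section, and $T^*L\times\C$ has no closed exact Lagrangian submanifold \cite{Gro}.
\item[(R2)] Every exact Lagrangian torus in $T^*\T^2$ is Hamiltonian isotopic to the zero section \cite{DGI}.
\item[(R3)] Every closed exact Lagrangian submanifold of $T^*L$ has zero Maslov class \cite{Kra}.
\item[(R4)] In the convex contact type boundary of a compact symplectic $4$-manifold, no Legendrian knot bounds an embedded disk inducing its contact framing \cite{Gro,Eli90,Eli92}.
\item[(LG)] Let $\Psi$ be a continuous proper map from a connected Hausdorff space to a convex subset of $\R^n$. If each point has an open neighborhood which $\Psi$ maps homeomorphically onto a convex set, then $\Psi$ is a homeomorphism onto a convex set \cite{BK}.
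\end{itemize}

\subsection{Stratification of the base}

\begin{lemma}\label{l:generic}
Let $(L_s)_{s\in D}$ be a definable family of compact smooth submanifolds of a Euclidean space, with $D$ open in $\R^d$. Over a dense open definable subset of $D$, the total space is an analytic submanifold and its projection is a submersion.
\end{lemma}

\begin{proof}
We allow ourselves to replace $D$ by dense open definable subsets. We first show that a definable function $u(s,z)$ on an open set, of class $C^k$ in $z$ for each $s$, may be assumed to be $C^k$. For $k=0$ this is in \cite[Chapter~6, \S2]{vdD}.

Let $k=1$. We may assume that $u$ and $d_zu$ are continuous, and that the graph of $u$ has a Whitney stratification whose strata project submersively to $D$. For $p$ in a stratum $\Gamma$, let $\tau(p)$ be the sum of $T_p\Gamma$ and of the tangent space to the graph of $u(s,\cdot)$. This is the graph of a linear form, which is continuous in $p$ by Whitney's condition (a). The form equals $du$ on a dense open definable set. Integrating along generic segments, we see that $u$ is $C^1$. For $k>1$, apply this to the $z$-derivatives of order less than $k$. All first derivatives of $u$ are then $C^{k-1}$ in $z$, and we conclude by induction.

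Now take $u(s,z)=\frac12\operatorname{dist}(z,L_s)^2$, on the set where this distance is less than $1$ and than the reach of $L_s$. This set may be assumed open. By Tamm's theorem \cite{vdDM2} there is a $k$ such that $u$ is analytic wherever it is $C^k$, so we may assume that $u$ is analytic. The total space is the image of the analytic retraction $(s,z)\mapsto(s,z-\nabla_zu)$, which preserves $s$. The lemma follows.
\end{proof}

\begin{proposition}\label{p:strat}
The base has a finite partition into connected definable analytic manifolds, called strata, such that the union $B_d$ of the strata of dimension at most $d$ is closed. For each stratum $S$ of dimension $d$:
\begin{enumerate}
\item $Z_S=\pi^{-1}(S)$ is an analytic submanifold and $Z_S\to S$ is a submersion. Some $d$ components $g=(g_1,\dots,g_d)$ of $F$ are coordinates on $S$.
\item Each $b\in S$ has arbitrarily small neighborhoods $V\cong D\times\operatorname{cone}(\ell)$, where $D$ is a ball and $\ell$ is a compact polyhedron. This product is compatible with the strata, and $S$ corresponds to the vertex. The projection to $D$ is $g$, and the cone coordinate $\delta\in[0,\varepsilon)$ is an analytic function of $F$.
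\item On $U=\pi^{-1}(V)$ the map $g$ is a submersion, and $(g,\delta):U\setminus Z_S\to D\times(0,\varepsilon)$ is a proper submersion.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $B_d$ has been constructed. Outside a subset of smaller dimension, it is a union of open pieces, each mapped homeomorphically by $F$ onto an analytic graph over an open set $D$ of a coordinate $d$-plane. Let $g$ be the corresponding coordinates, let $\psi:D\to\R^m$ parametrize the graph, and put $\delta=|F-\psi(g)|^2$. Lemma~\ref{l:generic} gives (1) at generic points. The zero set of $\delta$ in $B$ has dimension $d$, so it coincides with the piece near a generic point.

By the theorems of Sard and Hardt, $(g,\delta)$ is a submersion on $M$ and is locally trivial on $B$, compatibly with the higher strata, outside a nowhere dense definable subset of $D\times(0,\infty)$. The closure of this subset meets $D\times\{0\}$ in a nowhere dense set. This gives (2) and (3) at generic points. Let $B_{d-1}$ be the closure of the set of exceptional points.
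\end{proof}

Strata of dimension $n$, $n-1$ and $n-2$ will be called \emph{chambers}, \emph{walls} and \emph{ridges}. The fibers over the chambers are Liouville tori. Since all fibers are isotropic,
\begin{equation}\label{e:codim}
\operatorname{codim}Z_S\ge n-\dim S,
\end{equation}
with equality exactly when the fibers over $S$ are Lagrangian.

For $b\in S$ we keep the notations $V,U,g,\delta,\ell$, we normalize $g(b)=0$, and we take $U$ inside a tubular neighborhood $N$ of $L=L_b$. Put
\[ Q=U\cap\{g=0\},\qquad Y=Q\cap\{\delta=\varepsilon/2\}. \]
The sublevel sets of $\delta$ and the tubular neighborhoods of $L$ in $Q$ are cofinal families of collared neighborhoods. Hence $Y$ is homotopy equivalent to the normal sphere bundle of $L$ in $Q$.

\subsection{Symplectic slices}\label{ss:slices}

We cannot reduce by a torus action near $L$, since we do not know that there is one. We use Tischler's method \cite{Tis} to find a global cross-section instead.

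Lift $\partial/\partial g_i$ to a vector field $w_i$ on $Z_S$, and put $\alpha_i=\omega(w_i,\cdot)|_L$. This form is closed because the fibers are isotropic, and $\alpha_i(X_{g_j})=\delta_{ij}$. Pull it back to $N$ and approximate it by a closed analytic form $\beta_i$ with rational periods. After shrinking $U$, we have in operator norm
\begin{equation}\label{e:beta}
\|(\beta_i(X_{g_j}))-I\|\le 1/4\quad\text{on }U.
\end{equation}
The periods of $(\beta_1,\dots,\beta_d)$ form a lattice, and integration defines a map $\varphi$ from $N$ to the quotient torus $\T^d$. By \eqref{e:beta}, $\varphi$ restricts to a submersion on every fiber contained in $U$. On $L$ it is onto on $\pi_1$, so $\Sigma=L\cap\varphi^{-1}(0)$ is connected and $L$ is a $\Sigma$-bundle over $\T^d$.

For $c\in D$ define the \emph{slice}
\[ X_c=U\cap\{g=c,\ \varphi=0\}. \]
It is a transversal to the characteristic foliation of the coisotropic submanifold $\{g=c\}$. So it is symplectic of dimension $2(n-d)$, and the components of $F$ commute on it. The fibers of $F|_{X_c}$ are the components of the smooth isotropic manifolds $L_{b'}\cap\varphi^{-1}(0)$. Thus $F|_{X_c}$ is a spherical system with $n-d$ degrees of freedom. Every fiber in $U\cap\{g=c\}$ meets $X_c$, and the sublevel sets of $\delta$ in $X_c$ are connected.

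\section{Global action variables}\label{s:actions}

\subsection{Walls}\label{ss:walls}

Let $b$ lie on a wall. Then $Q$ is an oriented manifold of dimension $n+1$, and $Y$ is a disjoint union of Liouville tori $T$, one for each point of $\ell$. The fiber $L$ carries a locally free action of $\R^{n-1}$. Comparing $Y$ with the normal sphere bundle of $L$, we find three cases.
\begin{itemize}
\item \emph{Elliptic wall}: $L$ is an $(n-1)$-torus and $\ell$ is a point. The map $\pi_1(T)\to\pi_1(L)$ is onto. Its kernel is generated by a primitive class, the \emph{vanishing class}.
\item \emph{Two-sided wall}: $L$ is a two-sided hypersurface of $Q$ and $\ell$ has two points. On each side $T\to L$ is a homotopy equivalence.
\item \emph{One-sided wall}: $L$ is a one-sided hypersurface of $Q$ and $\ell$ is a point. Then $T$ is homotopy equivalent to the orientation cover $\hat L$ of $L$.
\end{itemize}
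The foliation need not be smooth along a two-sided wall, as the function $y(y^2+\sin^2x)$ on the cylinder shows.

Let $M'$ be the preimage of the chambers and walls. The fundamental groups of the Liouville tori form a local system $\cL$ on the preimage of the chambers. We extend it to $M'$ as follows. Near an elliptic wall it is constant. Near a two-sided wall we identify it on both sides with $\pi_1(L)$. Near a one-sided wall we do the same on the double cover of $U$, and descend.

\subsection{Absence of monodromy}

Let $b$ lie on a ridge. Then $Y$ is connected, so by \S\ref{ss:walls} the graph $\ell$ is a circle or an arc. Each end of the arc is on an elliptic or a one-sided wall. The map $Y\to\ell$ is a torus bundle away from the walls. The fiber over a wall point is a submanifold of $Y$, so it is homotopy equivalent to the preimage of a small neighborhood of that point. By van Kampen's theorem, $\pi_1(Y)$ is the fundamental group of a graph of groups, with edge groups $\Z^n$ and with the attaching maps of \S\ref{ss:walls}.

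\begin{proposition}\label{p:monodromy}
The local system $\cL$ extends to $M$.
\end{proposition}

\begin{proof}
By \eqref{e:codim} and general position, it suffices to consider a ridge with Lagrangian fibers, and to show that $\cL$ has no monodromy along the meridian $\mathfrak m$ of its preimage. This meridian is the fiber of the normal circle bundle of $L$ in $Q$. So it generates a normal subgroup of $G=\pi_1(Y)$. Let $A\subset G$ be the image of the fundamental group of a Liouville torus. The monodromy is trivial on $A$. If $\ell$ has two elliptic ends then $G=A$, and we are done.

Suppose that $\ell$ has no elliptic end. Then $A\cong\Z^n$ is normal, $G/A$ is $\Z$ or $\Z_2*\Z_2$, and the monodromy is the action of $G$ on $A$ by conjugation. Neither quotient has a nontrivial finite normal subgroup. Hence either $\mathfrak m\in A$ or $\langle\mathfrak m\rangle\cap A=1$. Two normal subgroups with trivial intersection commute, so in both cases $\mathfrak m$ centralizes $A$.

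Suppose finally that one end is elliptic and the other is one-sided, with fiber $L'$. Then $A$ has rank at most $n-1$, and it is the kernel of the class $w\in H^1(Y;\Z_2)$ dual to $L'$. We must show that $w(\mathfrak m)=0$. If the surface $\Sigma$ were aspherical, $Y$ would be a closed aspherical manifold of dimension $n+1$, which the rank of $A$ forbids. So $\Sigma$ is $S^2$ or $\RP^2$. The oriented $3$-manifold $Y_0=Y\cap X_0$ is homotopy equivalent to the unit cotangent bundle of $\Sigma$, whose fiber is $\mathfrak m$.

If $\Sigma=\RP^2$, then $\mathfrak m$ is a square in $\pi_1(Y_0)=\Z_4$, so $w(\mathfrak m)=0$. If $\Sigma=S^2$ and $w(\mathfrak m)\ne0$, then $w^3\ne0$ on $Y_0\simeq\RP^3$. But $w$ is dual in $Y_0$ to the surface $\Sigma'=L'\cap X_0$, so
\[ w^3[Y_0]=w_1(\Sigma')^2[\Sigma']=\chi(\Sigma')\pmod 2. \]
As a fiber of $L'\to\T^{n-2}$, the surface $\Sigma'$ has aspherical components with virtually abelian fundamental groups. Hence $\chi(\Sigma')=0$, a contradiction.
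\end{proof}

We say that the system is \emph{framed} if it has no one-sided wall and a trivialization $\cL\cong\Z^n$ is given on $M'$.

\begin{corollary}
A spherical system on a simply connected manifold can be framed.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:monodromy}, $\cL$ is trivial. At a one-sided wall, the deck transformation of the homotopy torus $\hat L$ reverses orientation. It would give a monodromy of determinant $-1$.
\end{proof}

\subsection{The action map}

From now on the system is framed. For any $b\in B$, the inclusion of a nearby Liouville torus in $N$ defines a homomorphism
\[ \sigma_b:\Z^n\to\pi_1(N)=\pi_1(L_b). \]
These inclusions form a morphism of local systems on $U\cap M'$, which is connected and whose fundamental group maps onto $\pi_1(N)$. So $\sigma_b$ does not depend on the choices, and its image is central. For $b'\in V$, the composition of $\sigma_{b'}$ with $\pi_1(L_{b'})\to\pi_1(N)$ is $\sigma_b$. If $\lambda$ is a primitive of $\omega$ on a saturated open set, put
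\[ a_\lambda(b)=\sigma_b^*[\lambda|_{L_b}]\in\operatorname{Hom}(\Z^n,\R)=\R^n. \]
On the chambers these are the usual action variables. Changing $\lambda$ adds a locally constant function. An \emph{action map} is a map $a:B\to\R^n$ which is locally of the form $a_\lambda+\text{constant}$. Since $\omega$ is exact near every fiber, an action map exists as soon as $H^1(M;\R)=0$.

\begin{lemma}\label{l:action}
An action map is continuous, is an immersion on each stratum, and is definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. In particular it is finite-to-one.
\end{lemma}

\begin{proof}
By Hardt's theorem, the images under $\sigma_b$ of the basis vectors are represented by loops belonging to finitely many definable families. Their lengths are therefore uniformly bounded. Since $L_b$ is isotropic, the homotopy formula in $N$ gives an analytic primitive $\lambda$ vanishing at all points of $L_b$. Thus $a_\lambda(b')\to0$ as $b'\to b$. The integrals of $\lambda$ over these families are definable in $\R_{\mathrm{an,exp}}$ by \cite{CLR}.

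Along a stratum, $\partial a/\partial g_i=\sigma_b^*[\alpha_i]$. For $t\ne0$ the form $\sum t_i\alpha_i$ is positive on $\sum t_jX_{g_j}$ near $L_b$, so it is not exact on a nearby Liouville torus. Hence these derivatives are independent.
\end{proof}

Let $W$ be an elliptic wall and $v_W\in\Z^n$ its vanishing class. Since $\sigma_b(v_W)=0$ for $b\in W$, the function $\pair{a}{v_W}$ is constant on the closure of $W$.

\section{Convexity in codimension at most two}\label{s:local}

We say that $a$ is \emph{convex at $b$} if, for suitable signs of the classes $v_W$, it maps a neighborhood of $b$ homeomorphically onto a neighborhood of $a(b)$ in the cone
\[ C_b=\{\xi\in\R^n\mid\pair{\xi-a(b)}{v_W}\ge0\text{ for all elliptic walls $W$ with }b\in\overline W\}. \]
Convexity along $W$ fixes the sign of $v_W$ once and for all. The action map is convex on the chambers. If $n=1$ it is convex everywhere: it is the area enclosed around a point fiber, or the signed area measured from a circle fiber.

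\subsection{Reduction to the slices}

\begin{lemma}\label{l:lift}
Let $j$ be $1$ or $2$. If action maps with $j$ degrees of freedom are convex everywhere, then every action map is convex along the strata of codimension $j$.
\end{lemma}

\begin{proof}
Let $b$ lie on such a stratum, and let $K\cong\Z^j$ be the kernel of $\varphi_*\circ\sigma_b$. A fiber $L'\subset U$ over a chamber or a wall is a homotopy torus which fibers over $\T^d$. So the components of $L'\cap\varphi^{-1}(0)$ are tori, whose fundamental group is the image of $K$ in $\pi_1(L')$. It follows that each slice $X_c$ is framed by $K$ and has the same vanishing classes. Its action map is the restriction $a_K$ of $a$ to $K$. The cone $C_b$ is the preimage of a cone $C\subset\operatorname{Hom}(K,\R)$, which is the cone of $X_c$ at its central fiber for every $c$.

We first show that $(g,a_K)$ is a chart near $b$ with values in $\R^d\times C$. By hypothesis $a_K$ is injective on the base of $X_0\cap\{\delta\le\varepsilon'\}$ for some $\varepsilon'$. Choose a ball $\Omega$ centered at $a_K(b)$ whose closure misses the image of $X_c\cap\{\delta=\varepsilon'\}$ for all small $c$. On the base of $X_c\cap\{\delta<\varepsilon'\}$, the map $a_K$ is proper over $\Omega$. By (LG) it sends each component of the preimage of $\Omega$ homeomorphically onto a convex set. For the central component, this set coincides with $C$ near a point, and so it lies in $C$.

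Shrink $V$ so that $a_K(V)\subset\Omega$. The slices being connected, $(g,a_K):V\to\R^d\times C$ is now injective. The space $V$ is a topological manifold whose boundary is the closure of the elliptic walls, and this boundary is sent into $\R^d\times\partial C$. By invariance of domain, $(g,a_K)$ is a chart.

The classes $\sigma_b^*[\beta_i]$ form a basis of the annihilator of $K$. Choosing a complement, we write $a=(x,a_K)$, where $x\in\R^d$ is expressed in this basis. On a chamber, $\partial g_l/\partial x_i$ is the average of $\beta_i(X_{g_l})$ over the Liouville torus. By \eqref{e:beta}, we get $\|\partial x/\partial g-I\|\le1/3$ in the chart $(g,a_K)$. A generic segment with $a_K$ constant leaves the chambers at finitely many points only. By continuity, $x-g$ is therefore $\frac13$-Lipschitz in $g$ near $b$. So $(x,a_K)$ is a chart with values in $\R^d\times C$ as well.
\end{proof}

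In particular action maps are convex along all walls.

\subsection{Two degrees of freedom}\label{ss:two}

Let $n=2$, let $o$ be a stratum of dimension zero, and put $\Sigma=L_o$. Take $a=a_\lambda$, with $\lambda$ vanishing along $\Sigma$. We only consider the branches of walls issuing from $o$. By Lemma~\ref{l:action} we may assume that $a\ne0$ outside $o$ and that $|a|$ is strictly increasing along each wall.

Replace $V$ by a small set $\{|a|<r_0\}$. Then $a$ is proper from $V\setminus\{o\}$ to the punctured disk. It is a local homeomorphism at interior points, and at boundary points it is a chart onto a half-plane bounded by a line through $0$. Radial segments thus lift uniquely. Consequently there are two possibilities. If $\ell$ is a circle, $V$ is a cover of the disk branched at $0$. If $\ell$ is an arc, $V$ is a flat sector of some angle $\theta>0$ bounded by two elliptic walls $W_0,W_1$.

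\begin{lemma}\label{l:circle}
If $\ell$ is a circle, the cover has degree one and $\sigma_o$ is an isomorphism.
\end{lemma}

\begin{proof}
Since the system is framed, $\pi_1(Y)=\Z^2\times\Z$. As $Y$ is homotopy equivalent to the normal sphere bundle of $\Sigma$, the fiber $\Sigma$ is a $2$-torus and $\sigma_o\ne0$. Identify $N$ with a neighborhood of the zero section in $T^*\Sigma$. Choose a closed form $\eta$ on $\Sigma$ with $0<|\sigma_o^*[\eta]|<r_0$. The fibers on which $a=\sigma_o^*[\eta]$ are disjoint Lagrangian tori, and they become exact after translation by $-\eta$. By (R2) and (R1) there is only one of them, and it projects to $\Sigma$ by a homotopy equivalence.
\end{proof}

In the case of a sector we would like to use the hypersurface $\{|a|=r\}$, but it may fail to be smooth along the walls. The next lemma will allow us to correct it.

\begin{lemma}\label{l:dichotomy}
Let $W$ be a wall issuing from $o$. Let $f$ be the component of $F$ parametrizing it, normalized so that $f(o)=0$ and $f>0$ on $W$. After shrinking $V$, one of the following holds:
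\begin{enumerate}
\item $a\circ\pi$ is an analytic submersion near $Z_W$;
\item $\int\lambda(X_f)\,d\nu>0$ for every $X_f$-invariant probability measure $\nu$ on a fiber over $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_c$ be the fiber over the point of $W$ where $f=c$, and let $\alpha_c$ be its closed form from \S\ref{ss:slices}, so that $\alpha_c(X_f)=1$.

Suppose that $X_f$ has a continuous family of periodic orbits $\gamma_c\subset L_c$, for all small $c>0$. This is the case when $W$ is elliptic. The integral $\int_{\gamma_c}\lambda$ is the pairing of $a$ with a fixed class, so it tends to $0$ with $c$. Its derivative is $\int_{\gamma_c}\alpha_c>0$. Hence it is positive. If $L_c$ is a torus, the Poincar\'e--Bendixson theorem in the annulus $L_c\setminus\gamma_c$ shows that all recurrent orbits are periodic. They are homologous to $\pm\gamma_c$, and the sign is $+$ because $\alpha_c(X_f)=1$. So (2) holds.

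Now let $W$ be two-sided. Choose a component $h$ of $F$ independent of $f$, and write $h=\psi(f)$ on $W$, with $\psi$ analytic for small $c>0$. Let $k$ be the generic order of vanishing of $h-\psi(f)$ along the hypersurface $Z_W$, and let $P\subset Z_W$ be the set where the order is larger. This set is closed, definable, nowhere dense and invariant under $X_f$. For small $c$ it is trivial over $W$ by Hardt's theorem.

If $P$ is nonempty, then $P\cap L_c$ is a compact invariant definable set of dimension one. It is thus a finite union of periodic orbits, and we are in the previous case. If $P$ is empty, the function $\pm|h-\psi(f)|^{1/k}$, with the sign given by the side of $Z_W$, is an analytic submersion near $Z_W$. Together with $f$ it defines a regular integrable system with the same fibers as $F$. So (1) holds.
\end{proof}

\begin{lemma}\label{l:sector}
If $\ell$ is an arc, then $\theta\le\pi$.
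\end{lemma}

\begin{proof}
Fix $0<r<r_0$, and let $R=a_1\partial_{a_1}+a_2\partial_{a_2}$. If $H$ is a function of $a$, then $RH$ is the integral of $\lambda(X_H)$ against any invariant probability measure on the Liouville torus. We first modify $H=|a|$ so that $\{H=r\}$ becomes a smooth hypersurface of contact type.

Let $W$ be a wall for which case (1) of Lemma~\ref{l:dichotomy} fails, and let $p\in W$ be the point where $|a|=r$. By case (2) and weak compactness of measures, $Rf\ge\kappa>0$ on the chambers near $p$.

Moreover $f$ is a Lipschitz function of $a$ near $p$. Indeed its partial derivatives are averages of fixed closed forms evaluated on $X_f$. At a two-sided wall these forms are smooth near $L_p$. At an elliptic wall we also need the angular form around $Z_W$, which is bounded on $X_f$ because $X_f$ is tangent to $Z_W$.

For any $\eta>0$ there is a cutoff function $\chi$ of $a$, equal to $1$ near $p$ and with arbitrarily small support, such that $|a-a(p)|\,|d\chi|\le\eta$. Near $p$ put
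\[ H=\chi\,(r+f-f(p))+(1-\chi)\,|a|. \]
Since $r+f-f(p)-|a|=O(|a-a(p)|)$, we get $RH\ge\min(\kappa,r/2)-O(\eta)>0$ on the chambers. Along $W$, the functions $f-f(p)$ and $|a|-r$ have the same sign. So $\{H=r\}$ meets $W$ only at $p$, and near $p$ the function $H$ differs from $f$ by a constant.

Make this modification at each such wall. Then $H\circ\pi$ is smooth near $Y_H=\{H\circ\pi=r\}$. Every ergodic invariant measure of $X_H$ on $Y_H$ is carried by a fiber, and so gives $\lambda(X_H)$ a positive integral. We now average as in \cite{McD}. Let $\phi^t$ be the flow of $X_H$, and put
\[ \lambda'=\frac1\tau\int_0^\tau(\phi^t)^*\lambda\,dt. \]
For large $\tau$ we have $\lambda'(X_H)>0$ on $Y_H$, and $\lambda'-\lambda$ is exact. Hence $Y_H$ is the convex contact type boundary of the compact manifold $\{H\circ\pi\le r\}$.

The image $\pi(Y_H)$ is a compact $1$-manifold with exactly two boundary points, one on $W_0$ and one on $W_1$. So it contains an arc joining them. Suppose that $\theta>\pi$. Then this arc has an interior point $b$ at angle $\pi$ from $W_0$, and $\pair{a(b)}{v_{W_0}}=0$.

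On the Lagrangian torus $L_b$, the form $\lambda'$ is closed, nowhere zero, and of class $a(b)$. Its kernel therefore foliates $L_b$ by Legendrian circles of class $\pm v_{W_0}$. Such a circle is null-homotopic in the part of $Y_H$ lying over the arc from $W_0$ to $b$, whose boundary is $L_b$. By Dehn's lemma it bounds a properly embedded disk there. The framing of this disk is the one given by $L_b$. It is also the contact framing, since the contact planes are transverse to $L_b$. This contradicts (R4).
\end{proof}

Lemmas~\ref{l:circle} and~\ref{l:sector} show that $a$ is convex at $o$. With Lemma~\ref{l:lift} we obtain the following.

\begin{proposition}\label{p:local}
The action map of a framed spherical system is convex at every point of $B\setminus B_{n-3}$.
\end{proposition}

\section{Convexity of the base}\label{s:global}

From now on $M$ is compact and simply connected. By \S\ref{s:actions} there is a global action map $a$. Put $E=B_{n-3}$. We have no local information at the points of $E$, but $a(E)$ has dimension at most $n-3$, so generic triangles avoid it.

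\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{p:local}, $B\setminus E$ is a manifold with boundary. Its interior $B^\circ$ is dense in $B$ and connected, because its preimage has a complement of codimension at least two in $M$. On $B^\circ$ the map $a$ is a local homeomorphism. Call \emph{segment} a subset of $B$ which $a$ maps homeomorphically onto a straight segment, possibly a point.

Let $x,y\in B^\circ$, and join them in $B^\circ$ by a chain of segments with vertices $x=x_0,x_1,\dots,x_q=y$. For small $w\in\R^n$ we can translate the chain by $w$, obtaining vertices $x_i^w$. For almost all $w$, none of the triangles with vertices $a(x_0^w),a(x_i^w),a(x_{i+1}^w)$ meets $a(E)$. By Proposition~\ref{p:local} and (LG), each component of the preimage of such a triangle is mapped homeomorphically onto a convex set. By induction on $i$, the points $x^w$ and $y^w$ are joined by a segment. In particular $a(x)=a(y)$ implies $x^w=y^w$ for arbitrarily small $w$. So $a$ is injective on $B^\circ$.

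Let $b$ lie on an elliptic wall $W$, and suppose that $\pair{a(y)-a(b)}{v_W}<0$. For $x$ close to $b$ and $w$ small, the segment from $x^w$ to $y^w$ would leave the half-space $C_b$ while still in the chart at $b$, which is absurd. Hence $a(B)$ lies in the intersection $\Delta$ of these half-spaces. There are finitely many of them, one for each elliptic wall.

The set $O=\Int\Delta\setminus a(E)$ is connected and does not meet $a(B\setminus B^\circ)$. So $a(B)\cap O$ is nonempty, open and closed in $O$. Therefore $a(B)=\Delta$, which is thus a compact polytope, and $a$ is a homeomorphism over $O$.

Suppose that the finite set $a^{-1}(\xi)$ has several points. For a small ball $\Omega$ centered at $\xi$, the set $a^{-1}(\Omega)$ is then disconnected. But it contains the dense subset $a^{-1}(\Omega\cap O)$, which is homeomorphic to the connected set $\Omega\cap O$. This contradiction shows that $a:B\to\Delta$ is a homeomorphism. Over the chambers, the Liouville--Mineur theorem gives the torus action.
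\end{proof}

\section{Structure of the singular fibers}\label{s:fibers}

We identify $B$ with $\Delta$. The normals of the facets are the vanishing classes $v_W$.

\subsection{Faces of codimension two}

\begin{lemma}\label{l:maslov}
Consider a framed system and a trivialization of $(\det_\C TM)^{\otimes2}$ on a connected saturated open set. All Liouville tori in this set have the same Maslov class $\mu:\Z^n\to\Z$, and $\mu(v_W)=2$ for each elliptic wall $W$ that it meets.
\end{lemma}

\begin{proof}
For the first claim it suffices to cross a two-sided wall. In a Weinstein neighborhood of its fiber $L$, the tori on both sides are homotopy equivalent to $L$, so they become exact after translations by closed forms. By (R3) their Maslov classes vanish for the standard trivialization on $T^*L$. Any other trivialization adds the same class of $H^1(L;\Z)$ to both.

At an elliptic wall, $v_W$ is the oriented boundary of a disk in a two-dimensional slice. Along this circle, the tangent space of the torus is spanned by the tangent to the circle and by the fields $X_{g_i}$. These fields extend over the disk, where they frame its complex normal bundle. The tangent to the circle turns once, so $\mu(v_W)=2$.
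\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
A generic point of the face lies on a ridge. In its slice, $K=(\R v+\R v')\cap\Z^n$, and the normal sphere bundle of $\Sigma$ has fundamental group $K/(\Z v+\Z v')$, cyclic of order $k$. Since $\Sigma$ is isotropic in a symplectic $4$-manifold, it is a point, $S^2$ or $\RP^2$, and $k$ is $1$, $2$ or $4$ accordingly.

Choose a basis of $K$ in which $v=(1,0)$ and $v'=(q,k)$, with $q$ prime to $k$. The relation $v+v'\in kK$ is clear if $k\le2$. If $k=4$, use the standard trivialization on $T^*\RP^2$. Lemma~\ref{l:maslov} gives $\mu=(2,(1-q)/2)$. Modulo $2$, this class is the pullback of $w_1(\RP^2)$, which is nonzero because $K\to\pi_1(\RP^2)$ is onto. So $q\equiv-1\pmod4$.
\end{proof}

For later use, note that if $k>1$, the meridian of $\Sigma$ is the element of order two of $K/(\Z v+\Z v')$. This is the class of $(v+v')/2$.

\subsection{Fibers over the interior}

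Call $b\in\Int\Delta$ \emph{good} if $\sigma_b$ is an isomorphism. In this case the composition $T\to L_b\to K(\Z^n,1)$ is a homotopy equivalence, for a nearby Liouville torus $T$. So $L_b$ is orientable of dimension $n$, and $T\to L_b$ has degree $\pm1$. Being an isomorphism on $\pi_1$, such a map is onto on the homology of the universal covers. Hence it is a homotopy equivalence.

\begin{lemma}\label{l:leray}
Let $O$ be a simply connected open set of good points. Then $\Z^n\to\pi_1(\pi^{-1}(O))$ is onto, and its image has rank at least $n-\rank H^2(O;\Z)$.
\end{lemma}

\begin{proof}
The image is central. The corresponding covering is trivial near each fiber, so it is pulled back from $O$, and is trivial. The bound follows from the exact sequence $H^1(\pi^{-1}(O);\Z)\to\Z^n\to H^2(O;\Z)$ given by the Leray spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
We show that every interior point $b$ is good, by induction on the codimension $j$ of its stratum $S$. This is known for $j\le1$. For $j=2$, Lemma~\ref{l:circle} shows that nearby tori meet the slice in connected sets and that $K\to\pi_1(\Sigma)$ is an isomorphism. We conclude by comparing the fibrations of $T$ and of $L=L_b$ over $\T^{n-2}$.

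Let $j\ge3$. The normal spheres of $L$ in $Q$ are simply connected, so $\pi_1(L)=\pi_1(U\setminus Z_S)$. Since $S$ is a submanifold of $\R^n$, the set $V\setminus S$ is homotopy equivalent to $S^{j-1}$. By Lemma~\ref{l:leray}, $\sigma_b$ is onto, and it is injective unless $j=3$ and $\pi_1(L)$ has rank $n-1$. Let us exclude this case.

The group $\pi_1(\Sigma)$ would be abelian of rank two. A closed $3$-manifold with such a group has a one-ended universal cover, so it is aspherical by Poincar\'e duality, which is impossible in rank two. Hence $\Sigma=\T^2$, and $L$ is a homotopy torus of dimension $n-1$. Its cohomology is torsion free and injects in that of $T$, on which $c_1(M)$ vanishes. So the symplectic normal bundle of $L$, a complex line bundle, is trivial. We may then identify $N$ with a neighborhood of $L$ in $T^*L\times\C$.

The affine space $a(b)+\sigma_b^*H^1(L;\R)$ has dimension $n-1>\dim S$, so it contains a point of $V\setminus S$. The fiber over this point is Lagrangian, and it becomes exact after translation by a closed form on $L$. This contradicts (R1).
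\end{proof}

\subsection{Fundamental groups}

\begin{proof}[Proof of Theorem~\ref{thm:B}(3)]
Let $\Omega$ be a small ball centered at a point $b$ of the relative interior of $\Phi$. By Lemma~\ref{l:leray}, the preimage of $\Omega\cap\Int\Delta$ has fundamental group $\Z^n$. Its complement in the preimage of $\Omega\cap\Delta$ has codimension at least two. The pieces of codimension two lie over the elliptic walls and over the boundary ridges with Lagrangian fibers.

A ridge inside a facet is not of this kind. Indeed $v=v'$ there, so the normal sphere bundle of $\Sigma$ has fundamental group $\Z$, and $\Sigma$ is a circle. Thus the meridians generate $\Lambda_\Phi$, and the preimage of $\Omega\cap\Delta$ has fundamental group $\Z^n/\Lambda_\Phi$. This holds compatibly for all small $\Omega$, and these preimages are cofinal with the tubular neighborhoods of $L_b$.
\end{proof}

\subsection{The first Chern class}

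\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first formula follows from the action--angle variables over the chambers.

Let $M^\circ=\pi^{-1}(\Int\Delta)$. Since all interior points are good, the Leray spectral sequence shows that $H^*(M^\circ;\Z)\cong H^*(T;\Z)$ for a Liouville torus $T$. The section of $\det_\C TM$ given by a volume element of $T$ therefore extends to a nowhere zero section on $M^\circ$. So $c_1(M)$ is dual to a cycle $\sum m_S[Z_S]$ in $M\setminus M^\circ$, where $S$ runs over the elliptic walls and the boundary ridges with Lagrangian fibers.

By Lemma~\ref{l:maslov}, all Liouville tori have zero Maslov class for this section. For a trivialization extending across an elliptic wall $W$, the same lemma gives $\mu(v_W)=2$. Hence the section winds once around $Z_W$, that is, $m_W=1$ for the symplectic orientation. The manifold $Z_W$ is a Lagrangian torus bundle over $W$ with period lattice $\Z^n/\Z v_W$, so its symplectic volume is $\vol W$. Over a ridge with Lagrangian fibers, $Z_S$ has dimension $2n-2$ and has isotropic tangent $n$-planes, so $\omega^{n-1}$ vanishes on it. This proves the second formula.

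In the projective case, the canonical class pairs negatively with $[\omega]^{n-1}$. It is thus not pseudo-effective, and this implies that $M$ is uniruled \cite{BDPP}.
\end{proof}

\section{Relation to bending flows and toric degenerations}\label{s:relation}

\subsection{Bending flows}

For the bending flows with generic side lengths, the action variables are the lengths of the chosen diagonals, up to a factor $2\pi$, and $\Delta$ is cut out by the triangle inequalities \cite{KM}. Near a generic point where one diagonal length $d$ vanishes, these read $d\ge|x|$ and $d\ge|y|$. Here $x$ and $y$ are the differences of the other two sides in the two adjacent triangles.

If neither $x$ nor $y$ is constant, the normals are $(1,\pm1,0)$ and $(1,0,\pm1)$. Adjacent pairs have $k=1$, and the four normals generate a sublattice of index two. Theorem~\ref{thm:B} gives a factor $\Z_2$ in the fundamental group, which corresponds to the factor $SO(3)$ found in \cite{Bou}. If $y$ vanishes identically, we have a face of codimension two with $k=2$, which corresponds to the factor $S^2$.

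\subsection{Toric degenerations}

Continuous action variables filling a rational polytope are what Harada and Kaveh \cite{HK} obtain from a toric degeneration. Theorem~\ref{thm:A} produces them from the smoothness and isotropy of the fibers alone, and so attaches a toric variety to every spherical system on a compact simply connected manifold. By Theorem~\ref{thm:B}, the singularities of this variety in codimension two are of type $\frac12(1,1)$ or $\frac14(1,1)$.

This limits the toric degenerations which can correspond to spherical systems. For example, $\CP^2$ degenerates to $\mathbb P(p^2,q^2,r^2)$ for every Markov triple $(p,q,r)$ \cite{HP}, and the triangle has indices $p^2,q^2,r^2$ at its vertices. Only the triples $(1,1,1)$ and $(1,1,2)$ are allowed by Theorem~\ref{thm:B}. Both occur, the second for the system $(J_3,|J|^2)$, where $J$ is the momentum map of $SO(3)$.

We have not constructed a degeneration of $M$ to the toric variety of $\Delta$, and we do not know whether $\Delta$ determines $M$ as in Delzant's theorem.

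\subsection{The hypotheses}

The linear fibration $\T^{2n}\to\T^n$ shows that some condition on $\pi_1(M)$ is needed.

Isotropy cannot be dropped. Let $h_1,h_2$ be the height functions on $S^2\times S^2$, with values in $[0,1]$. All fibers of $(h_1,h_1h_2)$ are smooth, but the action $h_2$ is not constant on the fiber $\{h_1=0\}$.

Finally, smooth manifolds cannot be replaced by topological manifolds. Consider the elliptic K3 surface $y^2=x^3+p(t)$, where $p$ has degree twelve and simple roots, with the real part of its holomorphic symplectic form. The projection to $\CP^1\subset\R^3$ is an analytic integrable system on a simply connected manifold. Its singular fibers are cuspidal curves, which are Lagrangian and homeomorphic to spheres. Its base is a sphere, and $c_1=0$.

\begin{thebibliography}{99}

\bibitem{Ati} M.~F. Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. \textbf{14} (1982).

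\bibitem{BK} C.~Bjorndahl and Y.~Karshon, \emph{Revisiting Tietze--Nakajima: local and global convexity for maps}, Canad. J. Math. \textbf{62} (2010).

\bibitem{BMMT} A.~Bolsinov, V.~Matveev, E.~Miranda, and S.~Tabachnikov, \emph{Open problems, questions, and challenges in finite-dimensional integrable systems}, Philos. Trans. Roy. Soc. A \textbf{376} (2018).

\bibitem{BDPP} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem{Bou} D.~Bouloc, \emph{Singular fibers of the bending flows on the moduli space of 3D polygons}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem{BMZ} D.~Bouloc, E.~Miranda, and N.~T. Zung, \emph{Singular fibres of the Gelfand--Cetlin system on $\mathfrak u(n)^*$}, Philos. Trans. Roy. Soc. A \textbf{376} (2018).

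\bibitem{CKO} Y.~Cho, Y.~Kim, and Y.-G. Oh, \emph{Lagrangian fibers of Gelfand--Cetlin systems}, Adv. Math. \textbf{372} (2020).

\bibitem{CLR} G.~Comte, J.-M. Lion, and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000).

\bibitem{Del} T.~Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France \textbf{116} (1988).

\bibitem{DGI} G.~Dimitroglou Rizell, E.~Goodman, and A.~Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\CP^2$}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{vdDM2} L.~van den Dries and C.~Miller, \emph{Extending Tamm's theorem}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem{vdDM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

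\bibitem{Eli90} Y.~Eliashberg, \emph{Filling by holomorphic discs and its applications}, Geometry of low-dimensional manifolds~2, Cambridge University Press, 1990.

\bibitem{Eli92} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem{FD} L.~Feh\'er and H.~R. Dullin, \emph{Spherical singularities in compactified Ruijsenaars--Schneider systems}, arXiv:2604.18023.

\bibitem{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{Convexity properties of the moment mapping}, Invent. Math. \textbf{67} (1982).

\bibitem{HP} P.~Hacking and Y.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. \textbf{146} (2010).

\bibitem{HK} M.~Harada and K.~Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. \textbf{202} (2015).

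\bibitem{KM} M.~Kapovich and J.~J. Millson, \emph{The symplectic geometry of polygons in Euclidean space}, J. Differential Geom. \textbf{44} (1996).

\bibitem{Kerr} R.~Kerr, \emph{On spherical type singularities in integrable systems}, Ph.D. thesis, Loughborough University, 2021.

\bibitem{Kra} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. \textbf{17} (2013).

\bibitem{Ler} E.~Lerman, \emph{Contact cuts}, Israel J. Math. \textbf{124} (2001).

\bibitem{MNRSTW} A.~Marinkovi\'c, J.~Nelson, A.~Rechtman, L.~Starkston, S.~Tanny, and L.~Wang, \emph{Properties of contact toric structures and concave boundaries of linear plumbings}, arXiv:2501.08451.

\bibitem{McD} D.~McDuff, \emph{Applications of convex integration to symplectic and contact geometry}, Ann. Inst. Fourier \textbf{37} (1987).

\bibitem{RWZ} T.~Ratiu, C.~Wacheux, and N.~T. Zung, \emph{Convexity of singular affine structures and toric-focus integrable Hamiltonian systems}, arXiv:1706.01093.

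\bibitem{STV} E.~Shelukhin, D.~Tonkonog, and R.~Vianna, \emph{Geometry of symplectic flux and Lagrangian torus fibrations}, arXiv:1804.02044.

\bibitem{Tis} D.~Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology \textbf{9} (1970).

\bibitem{Zung96} N.~T. Zung, \emph{Symplectic topology of integrable Hamiltonian systems, I: Arnold--Liouville with singularities}, Compositio Math. \textbf{101} (1996).

\bibitem{Zung26} N.~T. Zung, \emph{Singularities of integrable dynamical systems: a survey from a personal perspective}, arXiv:2612.50208.

\end{thebibliography}

\end{document}
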